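\documentclass{article}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{observation}[lemma]{Observation}

\newcommand{\bx}{\mathbin{\square}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\out}{out}

\begin{document}
\title{Weighted Cover Pebbling with Zero Weights and a Counterexample to Graham's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A pebbling move takes two pebbles from a vertex of a graph and puts one on a neighbor. A distribution of pebbles covers a weight function $W$ if such moves can leave at least $W(v)$ pebbles on each vertex $v$. Vuong and Wyckoff gave a sufficient condition for covering a strictly positive weight function, and deduced the Stacking Theorem and a product formula. We extend their condition to all nonnegative weight functions. We also show that, for every support, the Stacking Theorem holds with fixed additive corrections once the nonzero weights are large. The product formula does not extend, even as an inequality: we construct a connected graph $G$ with $\pi(G\bx K_2)>\pi(G)\pi(K_2)$, which disproves Graham's Conjecture. Finally, we disprove the Target Conjecture of Herscovici, Hester and Hurlbert.
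\end{abstract}

\section{Introduction}

Place some pebbles on the vertices of a connected graph $G$, and allow moves that take two pebbles off a vertex and put one on a neighbor. Following a suggestion of Lagarias and Saks, Chung~\cite{ch} studied the pebbling number $\pi(G)$, the least number of pebbles that can reach any chosen vertex however they are placed. She recorded Graham's Conjecture, which states that $\pi(G\bx H)\le\pi(G)\pi(H)$ for the Cartesian product of any two connected graphs. Chung proved this when $H$ is complete and $G$ has the 2-pebbling property. For general graphs, Asplund, Hurlbert and Kenter~\cite{ahk} proved it with an extra factor of $2$.

Crull et al.~\cite{cr} replaced the single target by a weight function $W$, and asked for the least number $\Phi_W(G)$ of pebbles that can always meet all of the demands at once. For strictly positive $W$, Vuong and Wyckoff~\cite{vw} found a sufficient condition for a distribution to cover $W$. It yields the Stacking Theorem, proved independently by Sj\"ostrand~\cite{sj}, which says that the worst distribution is a single stack. It also yields the analogue of Graham's Conjecture for positive weights, with equality. Vuong and Wyckoff raised the problem of extending these results to weights that may vanish.

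For such weights, $\Phi_W$ has been determined on trees~\cite{xh,abbh}, and two general inequalities have been conjectured. The first is the product inequality $\Phi_{W_1\times W_2}(G\bx H)\le\Phi_{W_1}(G)\Phi_{W_2}(H)$, where $[W_1\times W_2](g,h)=W_1(g)W_2(h)$; it implies Graham's Conjecture (see~\cite{hhh1,xh}). The second is the Target Conjecture of Herscovici, Hester and Hurlbert~\cite{hhh2}, which says that among weight functions of a given total, one concentrated on a single vertex maximizes $\Phi_W(G)$. It is known for trees, cycles, complete graphs and cubes~\cite{hhh2}, and for some further families~\cite{hs,ah}. Alc\'on and Hurlbert~\cite{ah} proposed a stronger form.

In this paper we remove the positivity hypothesis from the theorem of Vuong and Wyckoff (Theorem~\ref{main}). This gives an upper bound on $\Phi_W(G)$ for every $W$, which is exact whenever the vertices of weight zero are simplicial. For an arbitrary support we prove an exact version of the Stacking Theorem for large weights (Theorem~\ref{large}). We then show that both conjectured inequalities are false. Graham's Conjecture itself fails, already for $H=K_2$ (Theorem~\ref{graham}). Also, for any $t$, putting one pebble on each of two vertices can require more pebbles than putting $t$ on any one vertex (Theorem~\ref{target}). The two constructions depend only on Section~2, and neither uses computer calculation.

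\section{Preliminaries}

We mostly follow the notation of~\cite{vw}. All graphs are finite, simple and connected.

\begin{definition}
A \emph{distribution} on $G$ is a nonnegative integer-valued function $D$ on $V(G)$, and $|D|=\sum_vD(v)$. A \emph{weight function} is a nonzero distribution $W$. We write $S$ for its support and $Z$ for $V(G)\setminus S$. We say that $D$ \emph{covers} $W$ if pebbling moves lead from $D$ to some $D'\ge W$. The least $m$ such that every $D$ with $|D|\ge m$ covers $W$ is $\Phi_W(G)$. We put
\[
V_x(W)=\sum_vW(v)2^{d(v,x)},\qquad SN_W(G)=\max_xV_x(W).
\]
With $1_v$ denoting a single pebble on $v$, we put $\pi_t(G)=\max_v\Phi_{t1_v}(G)$ and $\pi(G)=\pi_1(G)$.
\end{definition}

A stack on $x$ covers $W$ exactly when it has at least $V_x(W)$ pebbles, so $\Phi_W(G)\ge SN_W(G)$. The Stacking Theorem gives equality when $Z=\emptyset$. The Target Conjecture asserts that $\Phi_W(G)\le\pi_{|W|}(G)$.

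We regard a move from $p$ to $q$ as an arc $p\to q$. For a multiset of moves, $\inn(v)$ and $\out(v)$ count the moves into and out of $v$. The next lemma is a standard form of the No-Cycle Lemma~\cite{mo,cr,mc}.

\begin{lemma}\label{balance}
$D$ covers $W$ if and only if some multiset of moves satisfies
\begin{equation}\label{bal}
D(v)+\inn(v)-2\out(v)\ge W(v)\qquad\text{for all }v.
\end{equation}
In particular, whether $D$ covers $W$ depends only on $D-W$. A smallest such multiset has no directed cycle, and each of its moves begins a directed path of moves that ends in $S$.
\end{lemma}
\begin{proof}
Necessity is clear. Deleting a directed cycle preserves \eqref{bal}, and so does deleting a move into a vertex $v\in Z$ with $\out(v)=0$. This proves the last assertion. An acyclic multiset satisfying \eqref{bal} can be played in topological order, since each vertex then receives all of its pebbles before it sends any.
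\end{proof}

\begin{observation}\label{obs}
The following statements hold.
\begin{enumerate}
\item On a path $p_0,\dots,p_h$, give each pebble on $p_i$ the \emph{value} $2^i$. If the total value is at least $2^hf$, then $f$ pebbles can be gathered on $p_h$.
\item Take a spanning tree of $G$ rooted at $y$, and let $h(u)$ be the greatest distance from $u$ to a descendant of $u$. Then $\Phi_{1_y}(G)\le1+\sum_{u\ne y}2^{h(u)}$.
\end{enumerate}
\end{observation}

For both parts, move pebbles toward the target until every other vertex has at most one. In part~1 the total value is preserved, and less than $2^h$ of it remains off $p_h$. In part~2, which is a case of Hurlbert's Weight Function Lemma~\cite{wfl}, the sum $\sum_uD(u)2^{h(u)}$ never decreases.

The last two lemmas of this section measure how much single pebbles can help a stack.

\begin{lemma}\label{price}
Let $D$ consist of a stack on $x$ and one pebble on each vertex of a set $Y\subseteq Z\setminus\{x\}$, and fix a multiset of moves satisfying \eqref{bal}. Let $\phi$ be a positive function on $V(G)$ with $\phi(q)\le2\phi(p)$ for each of these moves $p\to q$. For $y\in Y$, put $\lambda(y)=\phi(y)$ if $y$ has a neighbor with larger $\phi$, and $\lambda(y)=0$ otherwise. Then
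\[
\sum_v\phi(v)W(v)+\sum_{p\to q,\ p\notin Y}\bigl(2\phi(p)-\phi(q)\bigr)\le\phi(x)D(x)+\sum_{y\in Y}\lambda(y).
\]
\end{lemma}
\begin{proof}
For $p\notin Y$, \eqref{bal} gives
\[
\phi(p)W(p)+2\phi(p)\out(p)\le\phi(p)D(p)+\phi(p)\inn(p).
\]
For $y\in Y$ with $\out(y)=k\ge1$ we have $\inn(y)\ge2k-1$, so
\[
\sum_{y\to q}\phi(q)\le k\bigl(\phi(y)+\lambda(y)\bigr)\le\phi(y)\inn(y)+\lambda(y).
\]
The outer inequality also holds when $k=0$. Add these inequalities over all vertices, and cancel $\sum_v\phi(v)\inn(v)=\sum_{p\to q}\phi(q)$.
\end{proof}

\begin{definition}
A \emph{route} is a sequence $L_0,\dots,L_h$ of disjoint nonempty vertex sets such that $L_0$ and $L_h$ are single vertices and every vertex of $L_i$ is adjacent to every vertex of $L_{i+1}$.
\end{definition}

\begin{lemma}\label{route}
Let $L_0,\dots,L_h$ be a route. Let $f_i,g_i$ be nonnegative integers with $g_0=0$, $g_i\le f_{i+1}$ and $f_i=2f_{i+1}-g_i$ for $0\le i<h$. Suppose that $L_i$ has at least $g_i$ occupied vertices. Then $f_h$ pebbles can be delivered to $L_h$ using $g_i$ pebbles from each inner set $L_i$ and
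\[
f_0=2^hf_h-\sum_i2^ig_i
\]
pebbles from $L_0$.
\end{lemma}
\begin{proof}
Of the $f_i$ pebbles sent into $L_i$, send $g_i$ to distinct occupied vertices and the other $2(f_{i+1}-g_i)$ to one vertex. This allows $f_{i+1}$ moves to any vertices of $L_{i+1}$.
\end{proof}

We say that the route \emph{borrows} $g_i$ pebbles from $L_i$ and has \emph{cost} $f_0$.

\section{Principal Results}

We first give a sufficient condition for covering that applies to every weight function.

\begin{definition}
A \emph{frame} for $W$ is a set $R\supseteq S$ such that distances in $G[R]$ equal those in $G$. For any vertex $v$ and any $t\in R$, some shortest path from $v$ to $t$ then stays in $R$ once it has entered $R$. Let $\ell(v)$ be the least integer such that, for every $t\in R$, such a path can be chosen with at most $\ell(v)$ vertices outside $R$. We call $v$ a \emph{distribution node} of $D$ if $D(v)\ge W(v)+2^{\ell(v)}$. For a nonempty set $F$ of vertices we put
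\[
\Psi_F(D)=\sum_{v\in R}D(v)2^{d(v,F)}+\sum_{v\notin R}D(v).
\]
\end{definition}

Note that $V(G)$ is always a frame and that $\ell=0$ on $R$. When $W$ is positive, the two sums in \eqref{hyp} below are empty, and the theorem is Theorem~3.4 of~\cite{vw}. The basic step of the proof is that of~\cite{vw,sj}, adapted so that it may start outside the frame.

\begin{theorem}\label{main}
Let $W$ be any weight function on $G$, let $R$ be a frame for $W$, and let $D$ be a distribution. Let $F$ be the set of distribution nodes of $D$, or any single vertex if there are none. If for every $x\in F$
\begin{equation}\label{hyp}
\Psi_F(D)\ge V_x(W)+\sum_{z\in R\cap Z}\bigl(2^{d(z,x)}-2^{d(z,F)}\bigr)+\sum_{v\notin R\cup\{x\}}\bigl(2^{\ell(v)}-1\bigr),
\end{equation}
then $D$ covers $W$.
\end{theorem}
\begin{proof}
Add $1$ to both $D$ and $W$ on $R\cap Z$. This does not change the nodes, and by Lemma~\ref{balance} it does not change whether $D$ covers $W$. The new pair satisfies \eqref{hyp} with the first sum empty. So we may assume that $W$ is positive on $R$.

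Suppose that $D$ does not cover $W$. Then every distribution obtained from $D$ by moves has a \emph{deficient} vertex, one with fewer pebbles than its weight. Choose $f\in F$ and a deficient vertex $t$ with $h=d(f,t)$ least. Take a shortest path $f=p_0,\dots,p_h=t$ whose vertices outside $R$ are $p_0,\dots,p_{i-1}$, where $i\le\ell(f)$. By minimality $d(p_j,F)=j$ for all $j$, and $p_j$ is occupied for $i\le j<h$.

If $D(f)\ge W(f)+2^i$, use $2^i$ pebbles of $f$ to provide one extra pebble on $p_i$, and then make the moves $p_i\to p_{i+1}\to\dots\to p_h$. This step changes $\Psi_F$ by
\[
2^h-2^i-\sum_{j=i}^{h-1}2^j=0.
\]
It creates no new node and touches no other member of $F$. If $f$ is no longer a node and $|F|>1$, remove $f$ from $F$. This cannot decrease $\Psi_F$.

Repeat, choosing $f$ and $t$ afresh each time. Each step lowers $|D|$, and a step is available whenever $f$ is a node. So the process stops with $F=\{x\}$ for some $x$ in the original set $F$, and with $D(x)\le W(x)+2^i-1$. No other vertex is then a node, and $t$ is deficient. Hence
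\[
\Psi_{\{x\}}(D)\le V_x(W)-2^h+(2^i-1)+\sum_{v\notin R\cup\{x\}}\bigl(2^{\ell(v)}-1\bigr).
\]
Since $i\le h$ and $\Psi$ has never decreased, this contradicts \eqref{hyp}.
\end{proof}

We next fix the support $S$ and let the weights grow. Call two vertices \emph{equivalent} if they have the same distance to each vertex of $S$.

\begin{lemma}\label{stable}
There is a constant $C=C(G,S)$ with the following property. If $W$ has support $S$ and $W\ge C$ on $S$, then every $D$ with $|D|\ge SN_W(G)-1$ that does not cover $W$ has at most $C$ pebbles outside some equivalence class.
\end{lemma}
\begin{proof}
Put $K=|S|2^{\diam G}$. There are no reals $\xi_{vs}\ge0$, for $v\in V(G)$ and $s\in S$, with
\[
\sum_v\xi_{vs}\ge W(s),\qquad\sum_s2^{d(v,s)}\xi_{vs}\le\max\{D(v)-K,0\},
\]
since otherwise we could cover $W$ by sending $\lceil\xi_{vs}\rceil$ pebbles from $v$ to $s$. Consider the cone of nonnegative pairs $(\phi,\psi)$ with $\psi(s)\le2^{d(v,s)}\phi(v)$ for all $v$ and $s$. It has a finite set of generators, depending only on $G$ and $S$. By Farkas' Lemma one of these satisfies
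\[
\sum_v\phi(v)\max\{D(v)-K,0\}<\sum_s\psi(s)W(s).
\]
Then $\psi\ne0$, so $\phi$ is positive, and we scale so that $\min\phi=1$. For each $x$ with $\phi(x)=1$, the inequality $V_x(W)-|D|\le1$ gives
\[
\sum_v\bigl(\phi(v)-1\bigr)D(v)+\sum_s\bigl(2^{d(x,s)}-\psi(s)\bigr)W(s)<1+K\sum_v\phi(v).
\]
All coefficients on the left are nonnegative, and $(\phi,\psi)$ comes from a finite list. So for large $C$ we have $\psi(s)=2^{d(x,s)}$ for all $s$, which makes all such $x$ equivalent, and the vertices with $\phi>1$ hold at most $C$ pebbles.
\end{proof}

Hoffmann, Matou\v sek, Okamoto and Zumstein~\cite{hmoz} proved that $\pi_t(G)$ is eventually linear in $t$. The next theorem is the corresponding statement for an arbitrary support.

\begin{theorem}\label{large}
For every nonempty $S\subseteq V(G)$ there are integers $w_0$ and $\omega(x)\ge0$, for $x\in V(G)$, such that
\[
\Phi_W(G)=\max_x\bigl(V_x(W)+\omega(x)\bigr)
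\]
whenever $W$ has support $S$ and $W\ge w_0$ on $S$.
\end{theorem}
\begin{proof}
Let $g_x(W)$ be the maximum of $|D|+1-V_x(W)$ over those $D$ that do not cover $W$ and have at most $C$ pebbles outside the class of $x$. A single stack shows that $g_x(W)\ge0$. By Lemma~\ref{stable}, $\Phi_W(G)=\max_x(V_x(W)+g_x(W))$ when $W\ge C$ on $S$.

Let $s\in S$. If $W$ is large enough, a distribution attaining $g_x(W+1_s)$ has at least $2^{d(x,s)}$ pebbles on some vertex equivalent to $x$. Removing that many leaves a distribution that does not cover $W$. Thus $g_x(W+1_s)\le g_x(W)$. So on the large weight functions with support $S$, the nonnegative integer $g_x$ is nonincreasing. It attains its minimum $\omega(x)$ there at some $W_x$, and equals $\omega(x)$ for all $W\ge W_x$.
\end{proof}

\section{Corollaries}

\begin{corollary}\label{bound}
For every weight function $W$ and every frame $R$,
\[
\Phi_W(G)\le\max_x\Bigl[V_x(W)+\sum_{z\in R\cap Z}\bigl(2^{d(z,x)}-1\bigr)+\sum_{v\notin R\cup\{x\}}\bigl(2^{\ell(v)}-1\bigr)\Bigr].
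\]
\end{corollary}
\begin{proof}
Apply Theorem~\ref{main}, using $\Psi_F(D)\ge|D|$ and $2^{d(z,F)}\ge1$.
\end{proof}

A vertex is \emph{simplicial} if its neighbors are pairwise adjacent. The following formula shows that the bound is often attained. Its case $Z=\emptyset$ is the Stacking Theorem.

\begin{corollary}
If every vertex of weight zero is simplicial, then
\[
\Phi_W(G)=\max_x\bigl(V_x(W)+|Z\setminus\{x\}|\bigr).
\]
\end{corollary}
\begin{proof}
A simplicial vertex is never an inner vertex of a shortest path. So $S$ is a frame with $\ell=1$ on $Z$, and Corollary~\ref{bound} gives the upper bound. For the lower bound, put $V_x(W)-1$ pebbles on $x$ and one on each vertex of $Y=Z\setminus\{x\}$. With $\phi(v)=2^{d(v,x)}$ we have $\lambda=0$ on $Y$, so by Lemma~\ref{price} this distribution does not cover $W$.
\end{proof}

\section{Graham's Conjecture}

For positive weights the Stacking Theorem gives $\Phi_{W_1\times W_2}(G\bx H)=\Phi_{W_1}(G)\Phi_{W_2}(H)$. We now show that without positivity the left side can be the larger. Throughout this section
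\[
s=2^{50},\qquad\gamma=2^{28},\qquad\delta=2^{23}=\gamma/32.
\]

\begin{definition}\label{graph}
The graph $G$ is built from the following disjoint parts:
\begin{itemize}
\item a path $u_{-10},u_{-9},\dots,u_{38}$, the \emph{spine}, whose first vertex is called $x$;
\item a vertex $r$;
\item five independent sets, the \emph{classes}, of sizes
\[
|B|=47\gamma,\quad|M|=24\gamma,\quad|N|=2\gamma,\quad|A|=2\gamma,\quad|T|=24\gamma,
\]
where $B$ is divided into $47\cdot2^{11}$ blocks $B_i$ of size $2^{17}$, and $A$ into $2^{13}$ blocks $A_j$ of size $2^{16}$;
\item further paths, the \emph{lanes}: a lane $b^i_1,\dots,b^i_{38}$ for each $B_i$, a lane $a^j_4,\dots,a^j_{33}$ for each $A_j$, and the two lanes $v_2,\dots,v_{33}$ and $z_{33},\dots,z_{38}$.
\end{itemize}
Each lane vertex with subscript $k$ is joined to $u_k$. The remaining edges are the following complete joins:
\begin{itemize}
\item $B$ to $u_0$, $v_2$ and $M$, and each $B_i$ to $b^i_1$;
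\item $M$ to $u_2$ and $N$;
\item $N$ to $u_2$ and $A$;
\item $A$ to $u_3$, and each $A_j$ to $a^j_4$;
\item $T$ to $u_{33}$, $v_{33}$, $z_{33}$ and every $a^j_{33}$;
\item $r$ to $z_{38}$ and every $b^i_{38}$.
\end{itemize}
\end{definition}

The idea is as follows. A stack on $x$ needs $s$ pebbles to reach $r$. Single pebbles on the $49\gamma$ vertices of $B\cup N$ lower this by $\gamma$. Single pebbles on the $50\gamma$ vertices of $M\cup A\cup T$ lower it by $2\gamma$, but $M$ is too small for this saving to be made twice. Mixing the two patterns gives much larger savings, and so $\pi(G)$ is close to $s+48\gamma$. In $G\bx K_2$ the two patterns can be put in different layers, where they do not help each other. The failure of a saving to repeat is the same phenomenon that denies the Lemke graph the 2-pebbling property.

\begin{lemma}\label{lower}
$\pi(G\bx K_2)\ge2s+97\gamma$.
\end{lemma}
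\begin{proof}
Call the two copies of $G$ the top and the bottom. Let $Y$ consist of the top copies of $M,A,T$ and the bottom copies of $B,N$, so that $|Y|=99\gamma$. Put one pebble on each vertex of $Y$ and $X$ pebbles on the top copy of $x$. It suffices to show that reaching the bottom copy of $r$ requires $X\ge2s-2\gamma$.

Take a sequence of moves that stops when this vertex is first reached. We distinguish three cases, and in each we call certain lanes \emph{special}. Say that a lane $a^j$ \emph{fires} if some move goes from the top copy of $a^j_{33}$ to the top copy of $T$.
\begin{itemize}
\item[I.] The last move starts at the bottom copy of some $b^i_{38}$. This lane $b^i$ is special.
\item[II.] Case I fails, and at most one lane fires. That lane, if any, is special.
\item[III.] Case I fails, and at least two lanes fire. Two of them are chosen as special.
\end{itemize}
Define $\phi$ by the table below. An entry $(p,q)$ means that $\phi=2^p$ on the top copy and $\phi=2^q$ on the bottom copy.
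\[
\begin{array}{l|ccc}
 & \text{I} & \text{II} & \text{III}\\ \hline
u_k & (k,k+1) & (k,k+1) & (k,k+1)\\
B & (1,2) & (1,2) & (1,2)\\
M & (2,2) & (2,2) & (2,2)\\
N & (2,3) & (2,3) & (3,3)\\
A & (3,3) & (3,3) & (4,3)\\
T & (33,33) & (34,34) & (34,34)\\
v_k & (k,k) & (k,k) & (k,k)\\
b^i_k,\text{ not special} & (k+1,k+1) & (k+1,k+1) & (k+1,k+1)\\
b^i_k,\text{ special} & (k+1,k+2) & & \\
a^j_k,\text{ not special} & (k-1,k) & (k-1,k) & (k,k)\\
a^j_k,\text{ special} & & (k,k) & (k+1,k)\\
z_k & (k,k+1) & (k+1,k+2) & (k+1,k+2)\\
r & (39,41) & (40,41) & (40,41)
\end{array}
\]
Comparison with Definition~\ref{graph} shows that the exponents at adjacent vertices of $G\bx K_2$ differ by at most $1$, with two kinds of exception. The first consists of edges at the bottom copy of $r$. Only the last move uses such an edge, and in each case it goes from exponent $40$ to exponent $41$. The second consists of the top edges between $T$ and the nonspecial $a^j_{33}$ in Case~II, and no move crosses these toward $T$. Thus $\phi(q)\le2\phi(p)$ for every move $p\to q$, and Lemma~\ref{price} applies.

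We read off from the table which vertices of $Y$ have a neighbor, in either layer, with a larger exponent.
\begin{itemize}
\item[I.] Only those of the special block $B_i$ do. Hence $\sum\lambda=2^{17}\cdot2^2=2^{19}$.
\item[II.] Only those of the special block $A_j$, if any, do. Hence $\sum\lambda\le2^{16}\cdot2^3=2^{19}$.
\item[III.] Only those of $M$ and of the two special blocks $A_j$ do. Hence
\[
\sum\lambda=24\gamma\cdot2^2+2\cdot2^{16}\cdot2^4=3\cdot2^{33}+2^{21}<2^{35}.
\]
\end{itemize}
In Case III each special lane fires by a move from exponent $34$ to exponent $34$. These two moves contribute $2^{35}$ to the left side of Lemma~\ref{price}, which exceeds $\sum\lambda$. So in every case $2^{41}\le2^{-10}X+2^{19}$, that is, $X\ge2s-2\gamma$.
\end{proof}

For the next three lemmas, let $D$ be a distribution on $G$ with
\[
|D|\ge s+48\gamma+8\delta.
\]
Let $\beta,\mu,\nu,\alpha,\tau$ be the numbers of occupied vertices in $B,M,N,A,T$ respectively, and let $\sigma\le99\gamma$ be their sum. Set aside one pebble on each occupied class vertex and lane vertex, and call all other pebbles \emph{loose}. There are fewer than $\delta$ lane vertices, so the number $L$ of loose pebbles satisfies
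\begin{equation}\label{loose}
L\ge s+48\gamma+7\delta-\sigma\ge s-51\gamma.
\end{equation}
Every class or lane vertex has a neighbor $u_k$ with $0\le k\le38$. If it has $c\ge1$ loose pebbles, then it has $c+1$ pebbles, and so it can send at least $c/2$ to that neighbor.

\begin{lemma}\label{tor}
$D$ covers $1_r$.
\end{lemma}
\begin{proof}
We may assume that $D(r)=0$. Let $J$ be the number of loose pebbles not on $u_{-10},\dots,u_0$. If $J\ge4\delta$, send pebbles to the spine as just described. On the path $u_{-10},\dots,u_{38},z_{38},r$, of length $50$, the total value is then at least
\[
(L-J)+2^9J\ge s-51\gamma+511\cdot4\delta>s,
\]
and Observation~\ref{obs} applies.

So assume that $J<4\delta$, and put
\[
\Delta=\sigma-48\gamma-2\delta\le51\gamma.
\]
By \eqref{loose} there are at least $s-\Delta+\delta$ pebbles on $u_{-10},\dots,u_0$. From these we gather at least $2^{40}-2^{-10}\Delta$ pebbles on $u_0$. We now measure value along the path $u_0,\dots,u_{33},z_{33},\dots,z_{38},r$, of length $40$. A pebble on $u_2$, $u_3$, $z_{33}$ or $r$ has value $4$, $8$, $2^{34}$ or $2^{40}$ respectively. If $\Delta\le0$, we are done.

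The \emph{saving} of a route from $u_0$ is the value that it delivers minus its cost. It suffices to find a route that delivers value at most $2^{40}$ and saves at least $2^{-10}\Delta$. We can afford such a route, and after using it the total value is at least $2^{40}$. Lemma~\ref{route} provides the following five.
\begin{itemize}
\item[(a)] Let $B_i$ be a block with the greatest number $\beta_i$ of occupied vertices. The route $u_0,B_i,b^i_1,\dots,b^i_{38},r$ delivers one pebble, borrowing $\beta_i$ from $B_i$. It saves $2\beta_i\ge2^{-10}\beta/47$.
\item[(b)] Suppose that $\beta\ge\delta$ and $\tau\ge1$. The route $u_0,B,v_2,\dots,v_{33},T,z_{33}$ delivers one pebble, borrowing $\delta$ from $B$ and $1$ from $T$. It costs $2^{34}-2\delta$ and saves $2\delta$.
\item[(c)] Suppose that $\beta,\mu\ge\delta$. The route $u_0,B,M,u_2$ delivers $\delta$ pebbles, borrowing $\delta$ from each of $B$ and $M$. It costs $2\delta$ and saves $2\delta$.
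\item[(d)] Suppose that $\beta,\nu,\alpha\ge\delta$. The route $u_0,B,M,N,A,u_3$ delivers $\delta/2$ pebbles, borrowing $\delta$ from $B$ and $\delta/2$ from each of $N$ and $A$. It costs $2\delta$ and saves $2\delta$.
\item[(e)] Suppose that $\mu\ge16\gamma=2^{32}$ and $\tau\ge1$. Let $A_j$ be a block with the greatest number $\alpha_j$ of occupied vertices. The route
\[
u_0,B,M,N,A_j,a^j_4,\dots,a^j_{33},T,z_{33}
\]
delivers one pebble, borrowing $1$ from $T$, $\alpha_j$ from $A_j$, $\nu$ from $N$, and $f_3$ from $M$. Here $f_5=2^{30}$, $f_4=2^{31}-\alpha_j$ and $f_2=f_3=2^{32}-2\alpha_j-\nu$. It costs $4f_3$ and saves $8\alpha_j+4\nu\ge2^{-10}(\alpha+\nu)$.
\end{itemize}

Suppose first that $\beta\ge\delta$. Since $2\delta=2^{-10}\cdot64\gamma$, any of (b), (c), (d) suffices. If none is available, then $\tau=0$, $\mu<\delta$ and $\min\{\nu,\alpha\}<\delta$. In that case $\sigma\le\beta+2\gamma+2\delta$, and $\beta\le47\gamma$ gives
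\[
\Delta\le\beta-46\gamma\le\beta/47.
\]
Thus (a) suffices.

Suppose next that $\beta<\delta$. If $\tau=0$ or $\mu<16\gamma$, then $\sigma\le44\gamma+\delta$ and $\Delta<0$. Otherwise (e) is available. It suffices because $\mu+\tau\le48\gamma$ gives $\Delta\le\alpha+\nu$.
\end{proof}

\begin{lemma}\label{tox}
$D$ covers $1_x$.
\end{lemma}
\begin{proof}
Measure value along the path $r,z_{38},u_{38},\dots,u_{-10}$, so that a pebble on $u_k$ has value $2^{40-k}\ge4$. Let $J$ be the number of loose pebbles not on $r$. Sending pebbles from the classes and lanes to the spine gives total value at least $(L-J)+2J$. So we may assume that $L+J<s$. Then \eqref{loose} gives
\[
\sigma>48\gamma+7\delta,\qquad J<51\gamma,\qquad D(r)=L-J>s-102\gamma.
\]
A pebble on $u_0$ has value $2^{40}$, and $102\gamma<2^{39}$. It therefore suffices to find a route from $r$ that delivers one pebble to $u_0$ at cost $2^{39}$.

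If some block $B_i$ has an occupied vertex, use $r,b^i_{38},\dots,b^i_1,B_i,u_0$, borrowing $1$ from $B_i$.

Otherwise $\beta=0$. The bound on $\sigma$ then forces $\mu,\tau\ge20\gamma$ and $\nu+\alpha>7\delta$. So either $\nu\ge2$, or some block $A_j$ has at least $4$ occupied vertices. Use the route
\[
r,z_{38},\dots,z_{33},T,a^j_{33},\dots,a^j_4,A_j,N,M,B,u_0,
\]
in which $T=L_7$, $A_j=L_{38}$ and $u_0=L_{42}$. Borrow $2$ from $M$, and either $2$ from $N$ or $4$ from $A_j$. In both cases $f_{38}=4$, so $f_8=2^{32}=16\gamma$. Borrowing $16\gamma$ from $T$ gives $f_7=2^{32}$ and $f_0=2^{39}$.
\end{proof}

\begin{lemma}\label{toy}
$D$ covers $1_y$ for every vertex $y\ne x,r$.
\end{lemma}
\begin{proof}
Form a spanning tree from the path $u_{-10},\dots,u_{38},z_{38},r$ by attaching every other vertex, as a leaf, to its neighbor on the spine. This tree has diameter $50$, and only $x$ and $r$ have eccentricity $50$. Root it at $y$, and fix a longest path from $y$. This path has length at most $49$, so it contributes less than $2^{49}$ to the sum in part~2 of Observation~\ref{obs}. For a vertex $u$ off this path, the tree contains a path of length at least $2h(u)+2$, so $h(u)\le24$. At most $49$ such vertices have $h(u)>0$. Hence
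\[
\Phi_{1_y}(G)\le2^{49}+49\cdot2^{24}+|V(G)|<s.\qedhere
\]
\end{proof}

\begin{theorem}\label{graham}
The graph $G$ of Definition~\ref{graph} satisfies
\[
\pi(G\bx K_2)\ge\pi(G)\pi(K_2)+2^{27}.
\]
Thus Graham's Conjecture is false, and so is the product inequality for nonnegative weight functions.
\end{theorem}
\begin{proof}
By Lemmas~\ref{tor}, \ref{tox} and \ref{toy}, $\pi(G)\le s+48\gamma+\gamma/4$. Since $\pi(K_2)=2$, Lemma~\ref{lower} gives $\pi(G\bx K_2)-\pi(G)\pi(K_2)\ge\gamma/2$.
\end{proof}

\section{The Target Conjecture}

Our second construction uses a rooted graph of small diameter on which the first pebble is far harder to guarantee at the root than the later ones.

\begin{definition}
Let $k\ge2$ and $q_i=2^{i+1}-1$. The graph $\Gamma$ has a root $o$ and \emph{branch vertices} on levels $1,\dots,k$. Level $1$ has a single vertex $v_1$, whose parent is $o$. Each vertex of level $i<k$ has $q_i$ children on level $i+1$. Each vertex of level $i$ is joined to its parent by a path of length $i$, its \emph{stem}, and to $o$ by a path of length $i+1$, its \emph{bypass}. These paths are internally disjoint. The \emph{standard distribution} has $q_k$ pebbles on each vertex of level $k$, and its size is $Q=q_1\cdots q_k$.
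\end{definition}

\begin{lemma}\label{gadget}
Let $D$ be a distribution on $\Gamma$ with $D(o)=0$, and let $j$ be the largest number of pebbles that it can bring to $o$. Then $|D|\le Q+4^{k+2}j$. If $j=0$, then $|D|\le Q-2^{\binom k2}$.
\end{lemma}
\begin{proof}
Treat the branch vertices from level $k$ to level $1$. In each formula, $i$ denotes the level of $v$. When the turn of $v$ comes, let it hold $p$ pebbles, $e_v$ of which came from its children. Let the interiors of its stem and bypass hold $p_1$ and $p_2$ pebbles. Using Observation~\ref{obs}, deliver $h_v=\lfloor(p+2p_2)/2^{i+1}\rfloor$ pebbles along the bypass and $f_v$ along the stem, where
\[
f_v=\begin{cases}\lfloor(p+2p_1)/2^i\rfloor & \text{if }h_v=0,\\ \lfloor2p_1/2^i\rfloor & \text{if }h_v>0.\end{cases}
\]
Then
\begin{equation}\label{local}
p+p_1+p_2\le q_i+2^{i-1}(f_v-1)+2^{i+2}h_v.
\end{equation}
For $h_v=0$ this is the average of $p+2p_2\le q_i$ and $p+2p_1\le2^i(f_v+1)-1$. For $h_v>0$ it follows from $p+p_2\le q_i+2^{i+1}h_v$ and $p_1\le2^{i-1}(f_v+1)$.

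Sum \eqref{local} over all branch vertices. The left sides add to $|D|+\sum_{v\ne v_1}f_v$, and the terms $q_i$ add to $Q+\sum_{v\ne v_1}1$. Grouping children by their parent gives
\begin{equation}\label{global}
|D|-Q\le(f_{v_1}-1)+\sum_{v:\,i<k}(2^i-1)(e_v-q_i)+\sum_v2^{i+2}h_v.
\end{equation}
Since $e_v-q_i\le2^{i+1}h_v$ and $f_{v_1}+\sum_vh_v\le j$, the first claim follows.

If $j=0$, then $f_{v_1}$ and all $h_v$ vanish, and no term on the right of \eqref{global} is positive. A vertex of level $i<k$ with $f_v=0$ has $e_v\le2^i-1=q_i-2^i$, so at least $2^i$ of its children deliver nothing. Hence at least $2^{\binom{k-1}2}$ vertices of level $k-1$ have $f_v=0$. Each of them contributes at most $-2^{k-1}$ to \eqref{global}.
\end{proof}

\begin{theorem}\label{target}
For every $t$ there is a graph $G$ with vertices $a\ne b$ such that
\[
\Phi_{1_a+1_b}(G)>\pi_t(G).
\]
In particular, the Target Conjecture is false.
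\end{theorem}
\begin{proof}
Take $k$ large, with $2^k\ge t$, and put $m=2^{6k}$. Start with \emph{principal} vertices $a$, $b$, $r_i$, $c_j$ and $x_{ij}$, for $1\le i,j\le m$. Join $x_{ij}$ to $r_i$ and to $c_j$, join $r_i$ to $a$, and join $c_j$ to $b$, by internally disjoint paths of length $6k$. Call this graph the \emph{core}. To form $G$, attach $m$ copies of $\Gamma$ by their roots at each $x_{ij}$. We show that
\[
\pi_t(G)\le m^3Q<\Phi_{1_a+1_b}(G).
\]

Suppose that $|D|\ge m^3Q$ and that $D$ cannot bring $t$ pebbles to some vertex $y$. Every vertex is within distance $3k$ of a principal vertex, and $\diam G\le30k$. So no vertex can be given $2^{31k}$ pebbles. The core has $2^{O(k)}$ vertices, and there are $m^3$ copies of $\Gamma$. If some copy could not deliver a pebble to its root from its other vertices, Lemma~\ref{gadget} would give
\[
|D|\le m^3Q-2^{\binom k2}+2^{O(k)},
\]
which is false for large $k$. Thus we can put $m$ pebbles on every $x_{ij}$ at once. From there we can put $m$ pebbles on every $r_i$ and then on $a$, or on every $c_j$ and then on $b$. So any one principal vertex can be given $m$ pebbles, and $y$ can be given $2^{-3k}m\ge t$. This contradiction proves the first inequality.

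Now put the standard distribution on every copy of $\Gamma$, and suppose that it covers $1_a+1_b$. Take a smallest multiset of moves as in Lemma~\ref{balance}. No move goes from a root into its copy of $\Gamma$, since a directed path from there to $a$ or $b$ would return to the root. The inner vertices of the stems, bypasses and core paths have degree two and start empty. So each of these paths is either unused or used from end to end in one direction. If a path of length $h$ delivers $f$ pebbles, it consumes at least $2^hf$ at its start.

By induction along a topological order, a branch vertex of level $i$ has at most $q_i$ pebbles in all, delivers at most one along its stem, and delivers none along any other path. Indeed, it receives at most one pebble from each child and none from elsewhere, and its other paths have length $i+1$. Hence each $x_{ij}$ receives at most $m$ pebbles from its copies of $\Gamma$.

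A delivery along a core path costs $m$ pebbles. The same induction therefore gives the following three statements together.
\begin{itemize}
\item Each $x_{ij}$ receives nothing along core paths, and makes at most one delivery.
\item A vertex $r_i$ can make a delivery only if it receives from all of $x_{i1},\dots,x_{im}$. By acyclicity it can then deliver only to $a$, and only once. The same holds for $c_j$ and $b$.
\item The vertex $a$ makes no delivery, since it would first have to receive along all $m$ of its paths. The same holds for $b$.
\end{itemize}
Since $a$ and $b$ both receive a pebble, some $r_i$ receives from its whole row and some $c_j$ from its whole column. Then $x_{ij}$ makes two deliveries, a contradiction.
\end{proof}

\section{Open Questions}

We have not given an exact formula for $\Phi_W(G)$ that is valid for all $W$. An easily computed one is unlikely, since deciding whether $\pi(G)\le k$ is $\Pi_2^{\mathrm P}$-complete~\cite{mc}. Our proof of Theorem~\ref{large} also gives no explicit threshold. How large must $w_0$ be in terms of $G$?

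Let $c$ be the least constant such that $\pi(G\bx H)\le c\,\pi(G)\pi(H)$ for all $G$ and $H$. The bounds of Section~5 and of~\cite{ahk} give $1+2^{-25}<c\le2$, and we do not know the true value. Our counterexample has about $2.7\cdot10^{10}$ vertices, and we have not tried to minimize this number. It would be interesting to find a small counterexample, and to decide whether Graham's inequality holds when $\pi(G)=|V(G)|$ and $\pi(H)=|V(H)|$.

\end{document}
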